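\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\ep}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}

\title[Solitary waves on shear flows]{Existence of large solitary capillary-gravity waves on arbitrary shear flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct solitary water waves of large amplitude, under gravity and surface tension, on an arbitrary unidirectional shear flow with bounded vorticity. If the Bond number exceeds an explicit constant, there is a wave at every subcritical Froude number. If it only exceeds $1/2$, there is a wave at every small Froude number. The troughs approach the bed as the Froude number tends to zero. The proof is a min-max construction with three ingredients: a perturbation of the action and of the shear flow, a bound for the derivative of the min-max values which is uniform in the perturbation, and a flow force inequality which takes us from almost every speed to every speed.
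\end{abstract}

\maketitle

\section{Introduction}

This paper concerns solitary waves on a layer of water of finite depth, under gravity and surface tension, when the water carries a shear current. Groves and Wahl\'en \cite{GW07} found such waves on a general current. Their waves are small, and travel at speeds close to those at which they bifurcate from the undisturbed flow. Large waves have been computed on linear currents \cite{GMW}, and have been constructed on general currents when there is no surface tension \cite{Wh}. To our knowledge it has remained open whether large solitary waves exist on a general current in the presence of surface tension. We show that they do, and that their speed can be prescribed.

We use units in which the depth at infinity, the gravity and the mass flux relative to the wave are equal to one. A \emph{shear profile} is a positive Lipschitz function $U$ on $[0,1]$ with $\int_0^1U=1$. It is the velocity far from the wave, in the frame of the wave. The remaining parameters are the Bond number $\beta$ and the Froude number $F$, formed with the mean relative velocity. Put
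\[
F_c^2=\int_0^1U^{-2}\,dy,\qquad \mu=\int_0^1U^2\,dy\ \geq 1 .
\]
Long linear waves are stationary at $F=F_c$ \cite{Burns}, and $F<F_c$ is called subcritical.

\begin{thm}\label{thm:main1}
Let $U$ be a shear profile and $\beta>0$. For almost every $F\in(0,F_c)$ such that
\begin{equation}\label{eq:H}
\beta>\frac12\Big(1+\frac{F^2U(1)^2}{2}\Big)^2+F^2(\mu+2),
\end{equation}
there is a solitary wave on $U$ with Froude number $F$ whose surface is a graph.
\end{thm}

Our second result removes the exceptional speeds in two ranges of the parameters.

\begin{thm}\label{thm:main2}
Let $U$ be a shear profile.
\begin{enumerate}
\item[(a)] If $\beta\geq(2+F_c^2U(1)^2)^2+5F_c^2\mu$, there is a solitary wave on $U$ for every $F\in(0,F_c)$. There is also $\beta_1(U)$ such that, for $\beta\geq\beta_1(U)$, none of these waves has a stagnation point. They are then smooth if $U$ is smooth.
\item[(b)] If $\beta>1/2$, there is $F_0(\beta,U)>0$ such that there is a solitary wave on $U$ for every $F\in(0,F_0)$.
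\end{enumerate}
In both cases the surfaces are graphs, and the least depth of the water tends to $0$ as $F\to0$.
\end{thm}

\begin{rmk}
For the existence statement in (a) we only use that $F<F_c$ and
\begin{equation}\label{eq:H2}
\beta>(2+F^2U(1)^2)^2+5F^2\mu .
\end{equation}
\end{rmk}

\begin{rmk}
Three comments on the scope of the theorems.
\begin{enumerate}
\item The vorticity $U'$ may be arbitrarily large, change sign, and have jumps. The bounds \eqref{eq:H} and \eqref{eq:H2} do not involve it.
\item At $F=0$ the surface is a static meniscus, and a meniscus reaches the bed as a graph only if $\beta\geq1/2$. So the number $1/2$ in (b) is the natural one, whatever the current. We do not prove non-existence below it, and the constant in (a) is not optimal.
\item The horizontal velocity of our waves is non-negative. For $\beta<\beta_1(U)$ we do not exclude pockets of water at rest relative to the wave. We do not treat currents which change direction, and we make no claim about symmetry or uniqueness.
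\end{enumerate}
\end{rmk}

We now state the equations. Write $b=F^2/2$ and $\Psi(y)=\int_0^yU$, and define $\cU$ on $[0,1]$ by $\cU(\Psi(y))=U(y)$. The water occupies $\Omega=\{0<y<d(x)\}$, where $d=1+\eta$, and $\theta=\arctan\eta'$ is the angle of the surface. The stream function $\psi$ satisfies
\begin{gather}
\Delta\psi\,\nabla\psi=\nabla\big(\tfrac12\cU(\psi)^2\big)\ \text{ in }\Omega,\qquad \psi=0\ \text{ on }y=0,\qquad \psi=1\ \text{ on }y=d,\label{eq:euler}\\
\beta(\sin\theta)'=\eta+b\big(q^2-U(1)^2\big),\qquad q(x)=|\nabla\psi(x,d(x))| .\label{eq:bern}
\end{gather}
These are the steady Euler equations and the Laplace--Young condition, for the velocity $F(\psi_y,-\psi_x)$ and the pressure $1-y+b(\cU(\psi)^2-|\nabla\psi|^2)$. Where $\nabla\psi\neq0$, equation \eqref{eq:euler} takes the usual form $\Delta\psi=(\cU\cU')(\psi)$. A \emph{solitary wave on $U$} is a solution with
\[
0\not\equiv\eta\in H^1(\RR)\cap C^2(\RR),\quad \inf d>0,\quad \psi\in C^1(\overline\Omega),\quad 0\le\psi\le1,\quad \Delta\psi\in L^\infty,
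\]
such that $\nabla\psi-(0,\cU(\psi))$ belongs to $L^2(\Omega)$ and tends to zero as $|x|\to\infty$.

\subsection*{Background on solitary waves with surface tension and vorticity}
Without vorticity, small solitary waves with strong surface tension go back to Amick and Kirchg\"assner \cite{AK}, and Buffoni \cite{Bu} obtained small waves by minimization. Hunter and Vanden-Broeck \cite{HV} followed the waves of depression numerically to large amplitude. With vorticity, the work closest to ours is the small-amplitude theory of Groves and Wahl\'en \cite{GW07,GW15}, recently extended to rotating flows by Sinambela \cite{Si}. See also \cite{HLTZ} for pure capillary waves on linear currents, and \cite{DZ,SWZ} for the different problem of waves that carry localized vorticity.

Large solitary waves without surface tension have been constructed by global bifurcation. This was done by Amick and Toland \cite{AT} for irrotational flow, and by Wheeler \cite{Wh}, Haziot and Wheeler \cite{HW} and Chu, Wang and Zhang \cite{CWZ} with vorticity. Those proofs preserve the monotonicity of the wave along the branch by a maximum principle, which does not carry over directly to \eqref{eq:bern}. Global branches with both surface tension and general vorticity are known for periodic waves; see Wahl\'en and Weber \cite{WW}. The survey \cite{survey} has further references.

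\subsection*{Overview of proofs}
Solitary waves are critical points of the action
\[
J(\eta)=\int_\RR\Big(\beta\big(\sqrt{1+\eta'^2}-1\big)+\frac{\eta^2}{2}\Big)dx-bK(\eta),
\]
where $K\geq0$ measures the kinetic energy of the disturbance. This functional is unbounded below, it does not control the slope or the distance to the bed, and $K$ need not be smooth because the flow can stagnate.

We follow the scheme by which Cheng and Zhou \cite{CZ} constructed spheres of constant mean curvature. They add a biharmonic term to an area-minus-volume functional. They then combine Struwe's monotonicity trick \cite{St} with Fatou's lemma, which gives energy bounds independent of the perturbation for almost every value of the parameter. An a priori estimate yields the remaining values. Bellazzini and Ruiz \cite{BR} used a similar uniform monotonicity argument for the Gross--Pitaevskii equation, where the remaining speeds in the plane were reached in \cite{GLQW}.

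Here $K$ plays the role of the volume and $b$ that of the mean curvature. Besides adding a biharmonic term, we penalize large slopes and flatten $U$ near the bed and the surface. The flattening rules out stagnation under any graph. Then $K$ is convex and of class $C^1$, as one sees by using the height of the streamlines as the unknown. That formulation is classical; see \cite{BBT,CSS}. Our compactness estimates depend on $U$ only through its bounds and its Lipschitz constant, so the flattening can be removed together with the other perturbations. The penalty disappears in the limit because $q^2\geq0$ in \eqref{eq:bern}.

The a priori estimate of \cite{CZ} comes from the Morse index. Ours comes from the flow force of Benjamin and Lighthill \cite{BL}, which shows that the action of a wave controls $\int\eta'^2$.

\subsection*{Organization}
Section~\ref{S:action} introduces the perturbed action and proves uniform estimates for its critical points. Section~\ref{S:minmax} produces critical points by min-max. In Section~\ref{S:limit} we remove the perturbation and prove Theorem~\ref{thm:main1}. Section~\ref{S:all} contains the a priori estimate and the proof of Theorem~\ref{thm:main2}. The appendix proves a standard boundary estimate.

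\section{The perturbed action}\label{S:action}

Let $\cC_\Lambda$ be the class of shear profiles with $\Lambda^{-1}\le U\le\Lambda$ and $|U'|\le\Lambda$. We call $U$ \emph{regular} if it is smooth, and constant near $0$ and near $1$. Every profile is a uniform limit of regular profiles from a single class $\cC_\Lambda$.

In this section $U\in\cC_\Lambda$ is regular, and we extend $U$ and $\cU$ to $\RR$ by constants. Then $\gamma=\cU\cU'$ is smooth with compact support in $(0,1)$. Since $\gamma(\Psi(y))=U'(y)$, we have $|\gamma|\le\Lambda$. We use without comment the $C^{1,\alpha}$ estimates up to the boundary for functions with bounded Laplacian in $C^{1,\alpha}$ domains \cite[Section 8.11]{GT}, and the Hopf lemma in such domains.

\subsection{Definitions and preliminaries}
Let
\[
f(p)=\frac{|p|^2}{1+p_2}\qquad (p_2>-1).
\]
Its Hessian is positive definite, with determinant $4(1+p_2)^{-4}$, and
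\begin{equation}\label{eq:f}
p\cdot\nabla f(p)=f(p)\Big(1+\frac1{1+p_2}\Big).
\end{equation}
For a number $d=1+\eta>0$ put
\[
k(d)=\min\Big\{\int_0^1U^2f(0,w_s)\,ds:\ w(0)=0,\ w(1)=\eta\Big\},\qquad V(d)=\frac{\eta^2}2-bk(d).
\]
The minimizer $W(s;d)$ is given by $1+W_s=U/\sqrt{U^2-\lambda}$, with $\lambda<\min U^2$ determined by $d$. Indeed $U'$ vanishes at a minimum of $U$, so $\int_0^1U/\sqrt{U^2-\lambda}$ increases from $0$ to $\infty$ with $\lambda$. Since $\partial_dW_s>0$, we have $0\le\partial_dW\le1$. If $\lambda<0$ then $d\le1/\sqrt{-\lambda}$. Hence in all cases
\begin{equation}\label{eq:m}
\int_0^1\frac{U^2(\partial_dW)^2}{1+W_s}\,ds\le\int_0^1U\sqrt{U^2-\lambda}\,ds\le\mu+\frac1d .
\end{equation}
Jensen's inequality and the competitors $w_s=\eta$ and $w_s=\eta/(F_cU)^2$ give, with $C=C(\Lambda)$,
\begin{equation}\label{eq:k}
\frac{\eta^2}{\Lambda^2d}\le k(d)\le\frac{\mu\eta^2}{d},\qquad\quad k(d)\le(1+C\eta_-)\frac{\eta^2}{F_c^2}\quad\text{if }\eta\geq-\frac1C .
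\end{equation}

\subsection{The flow under a given surface}
For $0<\alpha\le1/2$ let $\cO^\alpha$ be the set of $\eta\in H^1\cap C^{1,\alpha}_b(\RR)$ with $\inf d>0$. Let $\cO=\{\eta\in H^2:\inf d>0\}\subset\cO^{1/2}$.

\begin{lemm}\label{lemm:flow}
For $\eta\in\cO^\alpha$ there is exactly one $\psi\in C^{1,\alpha}_b(\overline\Omega)$ with the boundary values in \eqref{eq:euler} such that
\[
\Delta\psi=\gamma(\psi),\qquad\psi_y\geq0,\qquad K(\eta):=\iint_\Omega\psi_x^2+(\psi_y-\cU(\psi))^2<\infty .
\]
It satisfies $\inf\psi_y>0$ and $|\psi_x|\le\|\eta'\|_\infty\psi_y$.
\end{lemm}

\begin{proof}
\emph{Existence.} In terms of $\chi=y-\Psi^{-1}(\psi)$, the integral above is $\iint U(y-\chi)^2|\nabla\chi|^2$. By the direct method it has a minimizer among the $\chi\in H^1(\Omega)$ with traces $0$ and $\eta$. The cross term $\cU(\psi)\psi_y$ is a derivative, so $\Delta\psi=\gamma(\psi)$ and
\[
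Q(\varphi)=\iint|\nabla\varphi|^2+\gamma'(\psi)\varphi^2\geq0
\]
for compactly supported $\varphi$. Thus $\psi\in C^{1,\alpha}_b$, and $\chi,\nabla\chi\to0$ at infinity. Because $\gamma$ has compact support in $(0,1)$, the maximum principle gives $0<\psi<1$ in $\Omega$, and the Hopf lemma gives $\psi_y>0$ on $\partial\Omega$.

For $\tau>\|\eta'\|_\infty$ the functions $v=\tau\psi_y\pm\psi_x$ solve $\Delta v=\gamma'(\psi)v$. They are positive on $\partial\Omega$ and for large $|x|$. So $v_-$ has compact support and $Q(v_-)=0$. Hence $v_-$ solves the same equation, and it vanishes by the strong maximum principle. This gives $|\psi_x|\le\|\eta'\|_\infty\psi_y$.

\emph{Uniqueness.} Let $\psi$ be any function as in the statement. The Hopf lemma, the strong maximum principle for $\psi_y$ and the behavior at infinity give $\inf\psi_y>0$. Define $w$ on $S=\RR\times(0,1)$ by $\psi(x,s+w(x,s))=\Psi(s)$. Then $w\in H^1(S)\cap C^1_b(\overline S)$ has traces $0$ and $\eta$, and $\inf(1+w_s)>0$. Changing variables gives
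\begin{equation}\label{eq:w}
K=\iint_SU^2f(\nabla w),\qquad\operatorname{div}\big(U^2\nabla f(\nabla w)\big)=0,\qquad U^2\partial_2f(\nabla w)=\cU(\psi)^2-|\nabla\psi|^2 .
\end{equation}
For $\varphi\in H^1(\RR)$ put $\ell_\eta(\varphi)=\iint_SU^2\nabla f(\nabla w)\cdot\nabla(s\varphi)$. If $\tilde w\in H^1(S)$ has traces $0$ and $\tilde\eta\in H^1(\RR)$, and $1+\tilde w_s>0$, then convexity and \eqref{eq:w} give
\begin{equation}\label{eq:convex}
\iint_SU^2f(\nabla\tilde w)\geq\iint_SU^2f(\nabla w)+\ell_\eta(\tilde\eta-\eta),
\end{equation}
with equality only for $\tilde w=w$. Taking $\tilde\eta=\eta$ proves uniqueness.
\end{proof}

We keep the notation $w$, $\chi$, $\ell_\eta$, and put
\[
N=U(1)^2-q^2,\qquad e_0(x)=\int_0^{d}(\psi_y-\cU(\psi))^2dy,\qquad e_1(x)=\int_0^d\psi_x^2\,dy .
\]
By \eqref{eq:w}, $\ell_\eta(\varphi)=\int N\varphi$ for compactly supported $\varphi$. By the definition of $k$ we have $e_0\geq k(d)$. Using $\tilde w=W(s;d(x))$ in \eqref{eq:convex}, together with \eqref{eq:m}, we obtain
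\begin{equation}\label{eq:excess}
0\le K(\eta)-\int k(d)=\int\big(e_0-k(d)\big)+e_1\le\int\Big(\mu+\frac1d\Big)\eta'^2 .
\end{equation}

\begin{lemm}\label{lemm:C1}
\begin{enumerate}
\item[(a)] Suppose $\eta_n$ is bounded in $H^1\cap C^{1,\alpha}_b$, that $d_n\geq d_0>0$, and that $\eta_n\to\eta$ locally uniformly. Then $w_n\to w$ in $C^1_{\loc}(\overline S)$, and the gradients $\nabla w_n$ lie in a fixed compact subset of $\{p_2>-1\}$.
\item[(b)] $K$ is convex and $C^1$ on $\cO$, with $DK(\eta)=\ell_\eta$. The derivative is bounded on bounded subsets of $\{\eta\in H^2:d\geq d_0\}$.
\end{enumerate}
\end{lemm}

\begin{proof}
The $\psi_n$ are bounded in $C^{1,\alpha}$, and $K(\eta_n)$ is bounded by \eqref{eq:k} and \eqref{eq:excess}. So every local limit of the $\psi_n$ is the function given by Lemma~\ref{lemm:flow} for $\eta$. The same applies to arbitrary translates of the sequence, and therefore $\partial_y\psi_n$ is bounded away from zero. This proves (a), and also the bound on $\ell_\eta$ in (b).

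By \eqref{eq:convex}, $\ell_\eta$ is a subgradient of $K$ at $\eta$. If $\eta_n\to\eta$ in $H^2$, then (a) gives
\[
c\|\nabla(w_n-w)\|_2^2\le(\ell_{\eta_n}-\ell_\eta)(\eta_n-\eta)\to0 .
\]
So the subgradient is continuous, which proves (b).
\end{proof}

\subsection{The perturbation, and surfaces of small amplitude}
Fix $\beta$, $\Lambda$, angles $0<\theta_1<\theta_2<\pi/2$ and $\sigma>0$, and put $L_i=\tan\theta_i$. We call a pair $(U,b)$, with $U\in\cC_\Lambda$ and $b>0$, \emph{admissible} if
\begin{equation}\label{eq:adm}
2b\le F_c^2-\sigma,\qquad\beta\cos\theta_2\geq2b(\mu+2)+\sigma,\qquad\beta(1-\cos\theta_1)>\tfrac12\big(1+bU(1)^2\big)^2 .
\end{equation}
If $F<F_c$ and \eqref{eq:H} holds, then $\theta_1,\theta_2,\sigma$ can be chosen so that $(U,b)$ and all uniformly nearby pairs in $\cC_\Lambda\times(0,\infty)$ are admissible. If $\beta>1/2$, one choice works for all small $b$. From now on all pairs are admissible. Constants depend only on $\beta,\Lambda,\theta_1,\theta_2,\sigma$ unless we say otherwise.

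Let $\Phi(p)=\sqrt{1+p^2}-1$. For $0<\ep\le1$ and $\eta\in\cO$ we define
\[
A_\ep(\eta)=\int\beta\Phi(\eta')+\frac{\eta^2}2+\frac{\ep^2}2\eta''^2+\ep^{-4}\big(|\eta'|-L_1\big)_+^4,\qquad J_{b,\ep}=A_\ep-bK .
\]
For $\ep=0$ we omit the last two terms, so that $J_{b,0}=J$. Critical points satisfy
\begin{equation}\label{eq:EL}
\big(T_\ep(\eta')-\ep^2\eta'''\big)'=\eta-bN,\qquad T_\ep(p)=\frac{d}{dp}\Big(\beta\Phi(p)+\ep^{-4}(|p|-L_1)_+^4\Big).
\end{equation}
By a critical point of $J$ we mean a solution $\eta\in\cO^\alpha\cap C^2$ of \eqref{eq:bern}. For $\ep>0$ and $m=(|\eta'|-L_1)_+$ we have
\begin{equation}\label{eq:penalty}
\sup m^3\le3\int m^2|\eta''|\le5\ep A_\ep(\eta).
\end{equation}

\begin{lemm}\label{lemm:small}
There are $\delta\in(0,1/2)$ and $c>0$ with the following properties.
\begin{enumerate}
\item[(a)] $V(d)\geq c\eta^2$ for $\eta\geq-\delta$. If $|\eta|\le\delta$ and $|p|\le L_2$, then
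\[
\beta\Phi(p)-b(\mu+1/d)p^2+V(d)\geq c(\eta^2+p^2).
\]
\item[(b)] Given $R$ and $\alpha$ there is $\delta_R>0$ such that $DJ_{b,\ep}(\eta)[\eta]\geq cA_\ep(\eta)$ whenever $0\le\ep\le1$, $\|\eta\|_{C^{1,\alpha}}\le R$ and $\|\eta\|_\infty\le\delta_R$.
\end{enumerate}
\end{lemm}

\begin{proof}
Part (a) follows from \eqref{eq:k}, \eqref{eq:adm} and $\Phi(p)\geq\frac12p^2\cos\theta_2$.

For (b), test \eqref{eq:w} with $(\pm w-\|\eta\|_\infty)_+$ and use \eqref{eq:f}. This gives $|w|\le\delta_R$, that is, $|\chi|\le\delta_R$. Now $\chi$ is bounded in $C^{1,\alpha}$ in terms of $R$ and $\Lambda$. By interpolation $\nabla\chi$, $\nabla w$ and $\eta'$ tend to zero uniformly as $\delta_R\to0$. Then \eqref{eq:f}, \eqref{eq:k} and \eqref{eq:excess} give
\[
\ell_\eta(\eta)=\iint_SU^2\nabla f(\nabla w)\cdot\nabla w\le(2+o(1))K(\eta)\le(2+o(1))\int\frac{\eta^2}{F_c^2}+(\mu+2)\eta'^2 .
\]
On the other hand $DA_\ep(\eta)[\eta]\geq\int\beta\cos\theta_2\,\eta'^2+\eta^2+\ep^2\eta''^2$, and the penalty vanishes. We conclude by \eqref{eq:adm}.
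\end{proof}

\subsection{Regularity of critical points}
The next lemma is proved in the appendix.

\begin{lemm}\label{lemm:rellich}
Let $\psi\in C^1(\overline\Omega)$ satisfy $0\le\psi\le1$, $|\Delta\psi|\le\Lambda_0$, and $\psi=1$ on the surface. Suppose $|\eta'|\le L_0$ and $d\geq d_0$ on $[x_0-1,x_0+1]$. Then
\[
\int_{x_0-r}^{x_0+r}q^2\,dx\le Cr^\alpha\qquad\text{for }r\le r_0 .
\]
Here $\alpha\in(0,1/2]$ depends only on $L_0$, and $C,r_0$ depend only on $L_0,d_0,\Lambda_0$.
\end{lemm}

We fix the exponent $\alpha$ which corresponds to $L_0=L_2$.

\begin{prop}\label{prop:reg}
Let $\eta$ be a critical point of $J_{b,\ep}$, where $0\le\ep\le1$, and suppose $|\eta'|\le L_2$.
\begin{enumerate}
\item[(a)] If $d_0\le d\le d_1$, then $\|\eta\|_{C^{1,\alpha}}\le C(d_0,d_1)$.
\item[(b)] If $\eta\not\equiv0$, then $\|\eta\|_\infty\geq\delta_0$, for a constant $\delta_0>0$.
\end{enumerate}
\end{prop}

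\begin{proof}
Let $z=T_\ep(\eta')-\ep^2\eta'''$. By \eqref{eq:EL} and Lemma~\ref{lemm:rellich}, $|z(x+t)-z(x)|\le Ct^\alpha$ for $0<t\le r_0$. The function $u=\eta'(\cdot+t)-\eta'$ tends to zero at infinity and satisfies
\[
a(x)u-\ep^2u''=z(\cdot+t)-z,\qquad a\geq\beta\cos^3\theta_2 .
\]
Evaluating at the extrema of $u$ gives $|u|\le Ct^\alpha$, which is (a). If $\|\eta\|_\infty\le1/2$, we may take $d_0=1/2$ and $d_1=3/2$. So (b) follows from (a) and Lemma~\ref{lemm:small}(b).
\end{proof}

\section{Existence of non-trivial critical points of the perturbed action}\label{S:minmax}

Fix a compact interval $\cI\subset(0,\infty)$, a sequence $\ep_j\to0$ in $(0,1]$, and regular profiles $U_j$ such that $(U_j,b)$ is admissible for all $b\in\cI$. The functional $J_{b,\ep_j}$ is formed with $U_j$.

\subsection{Admissible paths and the min-max value}
Choose a depth $d_*<\min\{1,\Lambda^{-2}\min\cI\}$. By \eqref{eq:k}, $V(d_*)$ is negative, uniformly in $j$ and in $b\in\cI$. Choose $\eta_*\in C_c^\infty(\RR)$ with $|\eta_*'|\le L_1$ and $d_*-1\le\eta_*\le0$, equal to $d_*-1$ on a long interval. Since $K\geq\int k(d)$, we have $J_{b,\ep_j}(\eta_*)<0$ once this interval is long enough. Define
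\[
\omega_j(b)=\inf_g\max_{t\in[0,1]}J_{b,\ep_j}(g(t)),
\]
where $g$ ranges over the continuous paths in $\cO$ from $0$ to $\eta_*$. By \eqref{eq:excess} and Lemma~\ref{lemm:small}(a), $J_{b,\ep_j}\geq c_j\|\eta\|_{H^2}^2$ near $0$. Together with the path $t\eta_*$, this gives
\[
0<\omega_j(b)\le\bar\omega:=A_1(\eta_*).
\]
The number $\bar\omega$ depends on $\cI$, but not on the profiles.

\subsection{The derivative estimate and bounded Palais--Smale sequences}
The next two lemmas adapt \cite[Section 3.2]{CZ}; see also \cite{St,Je}.

\begin{lemm}\label{lemm:fatou}
For almost every $b\in\cI$ there are $M$ and a subsequence along which $\omega_j$ is differentiable at $b$ and $|\omega_j'(b)|\le M$.
\end{lemm}

\begin{proof}
Since $K\geq0$, each $\omega_j$ is non-increasing, and $\int_\cI|\omega_j'|\le\bar\omega$. By Fatou's lemma $\liminf_j|\omega_j'|$ is finite almost everywhere.
\end{proof}

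Fix such a $b$ in the interior of $\cI$, and pass to the subsequence. Let
\[
\cN_j=\{\eta\in\cO:\ K(\eta)\le M+4,\ J_{b,\ep_j}(\eta)\le\bar\omega+1\}.
\]
On $\cN_j$ we have $A_{\ep_j}\le\bar\omega+1+b(M+4)$. So \eqref{eq:penalty} gives $|\eta'|\le L_2$ for large $j$. For Lipschitz functions, the bound $\int\eta^2/d\le\Lambda^2K$ keeps $d$ away from zero. Thus for large $j$,
\begin{equation}\label{eq:bounds}
\|\eta\|_{H^1}\le C,\qquad|\eta'|\le L_2,\qquad d\geq d_0\qquad\text{on }\cN_j,
\end{equation}
where $C$ and $d_0$ depend on $M$ and $\bar\omega$ but not on $j$. In particular $\cN_j$ is closed and bounded in $H^2$.

\begin{lemm}\label{lemm:PS}
For each large $j$ there is a sequence $\eta_n\in\cN_j$ with $J_{b,\ep_j}(\eta_n)\to\omega_j(b)$ and $DJ_{b,\ep_j}(\eta_n)\to0$.
\end{lemm}

\begin{proof}
We drop $j$ and $\ep_j$ from the notation. For large $n$ choose a path $g_n$ with
\[
\max J_b(g_n)\le\max J_{b-1/n}(g_n)\le\omega(b)+\frac{M+2}n .
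\]
At the points of $g_n$ where $J_b\geq\omega(b)-1/n$, we have $K=n(J_{b-1/n}-J_b)\le M+3$.

Suppose the lemma fails. Then there is $\tau<\min\{1,\omega(b)\}$ such that $\|DJ_b\|\geq\tau$ on $\cN'=\cN\cap\{|J_b-\omega(b)|\le\tau\}$. Cutting off a pseudo-gradient field, we get a locally Lipschitz field $X$ supported in $\cN'$, with $\|X\|\le1$ and $DJ_b[X]\le0$, such that
\[
DJ_b[X]\le-\tau/2\qquad\text{where }K\le M+\tfrac72\text{ and }|J_b-\omega(b)|\le\tau/2 .
\]
Its flow preserves $\cO$ and fixes $0$ and $\eta_*$. Since $DK$ is bounded on $\cN$, there is $t_0>0$ such that $K$ changes by at most $1/2$ in time $t_0$. After flowing $g_n$ for this time, the maximum of $J_b$ on the path is at most
\[
\omega(b)+\max\Big\{-\frac1n,\ -\frac\tau2,\ \frac{M+2}n-\frac{\tau t_0}2\Big\}.
\]
For large $n$ this contradicts the definition of $\omega(b)$.
\end{proof}

\subsection{Non-trivial critical points with uniform bounds}
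A sequence of surfaces may split into pieces which drift apart, as in \cite{Li}. We need one piece whose action is controlled.

\begin{lemm}\label{lemm:split}
Fix a regular $U$ and $b$, and let $\omega\geq0$. Suppose $\eta_n$ is bounded in $H^1\cap C_b^{1,\alpha}$, with $d_n\geq d_0>0$, $|\eta_n'|\le L_2$, $\liminf\|\eta_n\|_\infty>0$ and $\limsup J(\eta_n)\le\omega$. Then, after translating and passing to a subsequence, $\eta_n\to\eta$ in $C^1_\loc$, where $\eta\not\equiv0$ and $J(\eta)\le\omega$.
\end{lemm}

\begin{proof}
Let $\delta'\le\delta$ be positive and smaller than $\liminf\|\eta_n\|_\infty$. The set $\{|\eta_n|\geq\delta'\}$ is covered by a bounded number of unit intervals. So, along a subsequence, it lies within a bounded distance of points $x_n^1,\dots,x_n^l$, where $l\geq1$, $|x_n^i-x_n^{i'}|\to\infty$ for $i\ne i'$, and $\eta_n(\cdot+x_n^i)\to\eta^i\not\equiv0$ in $C^1_\loc$.

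Put $z^i=w^i-W(s;d^i(x))$. This function is in $H^1(S)\cap C^1_b$ and vanishes on $\partial S$. Let $\zeta_R(x)=\zeta(x/R)$, where $0\le\zeta\le1$ is smooth, equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For large $n$ we may estimate $K(\eta_n)$ by using in \eqref{eq:convex} the function
\[
\tilde w_n=W(s;d_n(x))+\sum_i(\zeta_Rz^i)(x-x_n^i,s).
\]
Indeed, on $\{|x-x_n^i|\le2R\}$ it converges in $C^1$, after translation, to $\zeta_Rw^i+(1-\zeta_R)W(s;d^i)$, and the $s$-derivative of this limit stays above $-1$. Thus
\[
J(\eta_n)\geq\int\Big(\beta\Phi(\eta_n')+\frac{\eta_n^2}2-b\int_0^1U^2f(\nabla\tilde w_n)\,ds\Big)dx .
\]
For large $R$, the integrand is non-negative outside the windows $|x-x_n^i|\le2R$, by \eqref{eq:m} and Lemma~\ref{lemm:small}(a). Letting $n\to\infty$ and then $R\to\infty$ gives $\sum_iJ(\eta^i)\le\omega$. As $\omega\geq0$, one of the terms is at most $\omega$.
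\end{proof}

\begin{coro}\label{coro:crit}
For almost every $b\in\cI$ there is a subsequence along which $J_{b,\ep_j}$ has a critical point $\eta_j\not\equiv0$ which satisfies \eqref{eq:bounds} and $J_{b,0}(\eta_j)\le\bar\omega$.
\end{coro}

\begin{proof}
Fix a large $j$ and take the sequence $\eta_n$ of Lemma~\ref{lemm:PS}. It is bounded in $H^2$, and $\liminf A_{\ep_j}(\eta_n)\geq\omega_j(b)>0$. Hence $\liminf\|\eta_n\|_\infty>0$, by Lemma~\ref{lemm:small}(b). Since $J_{b,0}\le J_{b,\ep_j}$, Lemma~\ref{lemm:split} gives a non-zero limit $\eta_j$ of translates with $J_{b,0}(\eta_j)\le\bar\omega$. By Lemma~\ref{lemm:C1}(a), $N$ converges locally uniformly. So $\eta_j$ solves \eqref{eq:EL}, and it inherits \eqref{eq:bounds}.
\end{proof}

\section{Convergence to a solitary wave}\label{S:limit}

We now remove the biharmonic term, the penalty and the flattening of $U$ in one step.

\begin{prop}\label{prop:limit}
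Let $U_j$ be regular, and let $(U_j,b_j)\to(U,b)$ uniformly, all these pairs being admissible. Let $\ep_j\geq0$ tend to $0$. Let $\eta_j$ be critical points of $J_{b_j,\ep_j}$ with $|\eta_j'|\le L_2$ and $0<d_0\le d_j\le d_1$. Then a subsequence of $(\eta_j,\psi_j)$ converges in $C^1_\loc$, up to the boundary, to a pair $(\eta,\psi)$ of class $C_b^{1,\alpha}$. This pair solves \eqref{eq:euler}, with $|\Delta\psi|\le\Lambda$ and $\psi_y\geq0$.

If all $\ep_j=0$, then \eqref{eq:bern} holds on $\RR$. If $\eta\in H^1$, then again \eqref{eq:bern} holds on $\RR$, and
\begin{equation}\label{eq:slope}
\eta\le bU(1)^2,\qquad\beta(1-\cos\theta)\le\tfrac12\big(1+bU(1)^2\big)^2,\qquad|\eta'|<L_1 .
\end{equation}
\end{prop}

\begin{proof}
The convergence follows from Proposition~\ref{prop:reg}(a) and $|\Delta\psi_j|\le\Lambda$. We can pass to the limit in \eqref{eq:euler}, because $\Delta\psi_j$ converges weakly while $\nabla\psi_j$ and $\cU_j(\psi_j)$ converge locally uniformly. Also $\ep_j^2\eta_j''''\to0$ in distributions. Near a point where $|\eta'|<L_1$ the penalty vanishes for large $j$. So \eqref{eq:bern} holds on the open set $\{|\eta'|<L_1\}$, and everywhere if $\ep_j=0$.

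Now let $\eta\in H^1$, so that $\eta,\eta'\to0$ at infinity. Put $a=bU(1)^2-\eta$, so that \eqref{eq:bern} reads $\beta(\sin\theta)'=bq^2-a$. At a positive maximum of $\eta$ this gives $a\geq0$. Hence $0\le a<1+bU(1)^2$ everywhere.

Let $\eta'(x_1)<0$, and let $x_0\in[-\infty,x_1)$ be the last zero of $\eta'$ before $x_1$. Suppose that $\eta'>-L_1$ on $(x_0,x_1)$. On this interval
\[
\beta(1-\cos\theta)'=\eta'(bq^2-a)\le-a\eta'=(a^2/2)' .
\]
Therefore $\beta(1-\cos\theta(x_1))\le\frac12(1+bU(1)^2)^2$, and $\eta'(x_1)>-L_1$ by \eqref{eq:adm}. In particular there is no first point at which $\eta'=-L_1$. Positive slopes are treated by reflection.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:main1}}
The statement is local in $b$. So we may choose $\Lambda,\theta_1,\theta_2,\sigma$, an interval $\cI$ and regular profiles $U_j\to U$ such that $(U,b)$ and $(U_j,b)$ are admissible for all $b\in\cI$. For almost every $b\in\cI$, take the $\eta_j$ of Corollary~\ref{coro:crit}. By Proposition~\ref{prop:reg}(b) we may translate them so that $|\eta_j(0)|\geq\delta_0$.

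The limit $(\eta,\psi)$ in Proposition~\ref{prop:limit} has $\eta\not\equiv0$. By \eqref{eq:bounds}, \eqref{eq:k}, \eqref{eq:excess} and Fatou's lemma, $\eta\in H^1$ and $\nabla\psi-(0,\cU(\psi))\in L^2$. This last function is uniformly continuous, so it tends to zero at infinity. Hence $(\eta,\psi)$ is a solitary wave.\qed

\medskip
If $U$ is itself regular, we may take $U_j=U$ and choose the translations by Lemma~\ref{lemm:split}. This gives the following refinement.

\begin{coro}\label{coro:regular}
Let $U$ be regular, with $(U,b)$ admissible for all $b\in\cI$. For almost every $b\in\cI$ there is a critical point $\eta\not\equiv0$ of $J$ which satisfies \eqref{eq:slope} and $J(\eta)\le\bar\omega$.
\end{coro}

\section{Improved existence result under additional assumptions}\label{S:all}

The bound on $K$ in Section~\ref{S:minmax} depends on $b$ in an uncontrolled way, but the bound on the action does not. We show that the action alone is enough.

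\subsection{The flow force}
Let $U$ be regular, let $\eta$ be a critical point of $J$, and put $\cS=e_0-e_1$. Then $\cS=\int_0^1U^2(f-w_x\partial_1f)\,ds$, and \eqref{eq:w} gives
\[
\partial_x\big[U^2(f-w_x\partial_1f)\big]=\partial_s\big[w_xU^2\partial_2f\big].
\]
Hence $\cS'=N\eta'$. Multiplying \eqref{eq:bern} by $\eta'$ and integrating from $-\infty$, we get the flow force identity
\begin{equation}\label{eq:force}
\beta(1-\cos\theta)=\frac{\eta^2}2-b\,\cS .
\end{equation}
We use it to eliminate $e_0$ from $J=\int\beta(\sec\theta-1)+\eta^2/2-b(e_0+e_1)$. With \eqref{eq:excess} this gives
\begin{equation}\label{eq:virial}
J(\eta)=\int\beta(\sec\theta-\cos\theta)-2be_1\ \geq\int\Big(\beta\cos\theta-2b\mu-\frac{2b}d\Big)\eta'^2 .
\end{equation}
Moreover $V(d)=\beta(1-\cos\theta)+b(\cS-k(d))$ and $|\cS-k(d)|\le(e_0-k(d))+e_1$. So
\begin{equation}\label{eq:V}
\int|V(d)|\le\int\Big(\beta+b\mu+\frac bd\Big)\eta'^2 .
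\end{equation}

\subsection{Uniform bound by the action}

\begin{prop}\label{prop:apriori}
There are $b_0,c>0$ with the following property. Let $U$ be regular and let $\eta$ be a critical point of $J$ satisfying \eqref{eq:slope}. If \eqref{eq:H2} holds, or if $b\le b_0$, then
\[
d\geq cb\qquad\text{and}\qquad J(\eta)\geq c\int\eta'^2 .
\]
\end{prop}

\begin{proof}
\noindent\textbf{Case 1: \eqref{eq:H2} holds.} That is, $\beta>4(1+bU(1)^2)^2+10b\mu$. By \eqref{eq:slope}, $\cos\theta>7/8$, so Lemma~\ref{lemm:flow} gives $\psi_x^2\le\psi_y^2/3$. Since $\int_0^d\psi_y\,dy=1$ and $\int_0^d\cU(\psi)\psi_y\,dy=\mu$, we get
\[
\cS\geq\frac23\int_0^d\psi_y^2\,dy-2\mu\geq\frac2{3d}-2\mu .
\]
Where $d\le1$, \eqref{eq:force} gives $b\,\cS\le1/2$. Therefore
\begin{equation}\label{eq:depth}
b/d\le\tfrac34+3b\mu ,
\end{equation}
and this is also true where $d\geq1$. The bracket in \eqref{eq:virial} is then at least $\frac78(4+10b\mu)-\frac32-8b\mu\geq2$.

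\smallskip
\noindent\textbf{Case 2: $b$ is small.} Then $d\le2$. Fix $x_0$ and let $\zeta(x)=e^{-|x-x_0|}$. Multiply $\Delta\psi=\gamma(\psi)$ by $\zeta(\psi-y/d)$, which vanishes on $\partial\Omega$. As $|\psi-y/d|\le1$ and $|\nabla(y/d)|\le C/d$, we get
\begin{equation}\label{eq:cacc}
\iint_\Omega\zeta|\nabla\psi|^2\le C\int\frac\zeta d .
\end{equation}

Next we bound the velocity on the bed from below. Given $x$, let $\rho=d(x)$, and consider the rectangle of points $(x',y)$ with $|x'-x|<\rho/(2+2L_1)$ and $0<y<3\rho/2$. The surface crosses it below its top. Let $\phi$ be the harmonic function in the rectangle which equals $1$ on the top and $0$ on the other sides. In the part of $\Omega$ inside the rectangle, the maximum principle gives $\psi+\frac\Lambda2y(\frac{3\rho}2-y)\geq\phi$. By scaling, $\phi_y(x,0)=c/\rho$. Hence $\psi_y(x,0)^2\geq c/d(x)^2-C$.

The field $(2\psi_x\psi_y,\psi_y^2-\psi_x^2)$ has divergence $2\psi_y\Delta\psi$, and its flux through the surface is $q^2dx$. Integrating against $\zeta$ and using \eqref{eq:cacc}, we find
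\[
\int\zeta q^2\geq\int\zeta\,\psi_y(x,0)^2-C\int\frac\zeta d\geq c\int\frac\zeta{d^2}-C .
\]
On the other hand, \eqref{eq:bern} and an integration by parts give $b\int\zeta q^2\le C$. So $b\int\zeta d^{-2}\le C$. Since $d$ is Lipschitz, it follows that $d(x_0)\geq cb$. By the Cauchy--Schwarz inequality it also follows that
\begin{equation}\label{eq:sqrtb}
b\int\frac\zeta d\le C\sqrt b .
\end{equation}

Now \eqref{eq:force}, \eqref{eq:cacc} and \eqref{eq:sqrtb} give $\int\zeta\eta^2\le C\int\zeta\eta'^2+C\sqrt b$. If $d(x_0)\le1/2$, the left side is bounded below by a positive constant. So for small $b$ we have $\int\zeta\eta'^2\geq c$ at every such $x_0$. Summing, we see that at most $C\int\eta'^2$ of the intervals $[n,n+1]$ meet $\{d\le1/2\}$. Applying \eqref{eq:sqrtb} on each of these intervals, we get
\[
b\int\frac{\eta'^2}d\le2b\int\eta'^2+L_1^2\,b\int_{\{d\le1/2\}}\frac1d\le C\sqrt b\int\eta'^2 .
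\]
As $\cos\theta\geq\cos\theta_1$, the conclusion follows from \eqref{eq:virial}.
\end{proof}

We also need two inequalities for parallel flows. Here $U$ is any shear profile.

\begin{lemm}\label{lemm:laminar}
Let $\eta>-1$ be a number, and let $\psi\in C^1[0,1+\eta]$ be non-decreasing from $0$ to $1$, with $\psi_y^2=\cU(\psi)^2-\lambda$ for a constant $\lambda$. Put $\cS=\int(\psi_y-\cU(\psi))^2dy$. Then $\eta$ and $\lambda$ have the same sign. If $\lambda<0$ then $\eta\lambda>2\cS$. If $\lambda>0$ then $F_c^2\cS<\eta^2$.
\end{lemm}

\begin{proof}
Let $t=\psi_y/\cU(\psi)$. Then $\int t\,dy=1$ and $\int t\,\cU^{-2}dy=F_c^2$. Also
\[
\eta=\int(1-t)\,dy,\qquad\lambda=\cU^2(1-t^2),\qquad\cS=\int\cU^2(1-t)^2dy .
\]
This proves the claim about signs. If $\lambda<0$, then $t>1$ and $\eta\lambda=\int\cU^2(1-t)^2(1+t)\,dy>2\cS$.

If $\lambda>0$, then $0\le t<1$. Let $\bar t<1$ be the mean of $t$ for the probability measure $(1-t)\,dy/\eta$. Then
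\[
F_c^2\cS=\int t(1-t^2)\,dy\int\frac{1-t}{1+t}\,dy\le2\bar t\eta\cdot\Big(1-\frac{\bar t}2\Big)\eta<\eta^2 .\qedhere
\]
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:main2}}
Choose $\Lambda$, depending only on $U$, and regular profiles $U_j\to U$ in $\cC_\Lambda$. In case (a), \eqref{eq:H2} holds for every $F<F_c$, and it implies \eqref{eq:H}. In case (b) we choose $\theta_1,\theta_2,\sigma$ once for all small $b$, and take $F_0$ so small that $b<b_0$. We make this choice for small $b$ in case (a) as well.

\smallskip
\noindent\textbf{Step 1: Existence.}
Let $\cI$ be a small interval around $b$. Corollary~\ref{coro:regular}, applied to each $U_j$, gives $b_j\to b$ and waves $\eta_j$ on $U_j$ with action at most $\bar\omega$. By Proposition~\ref{prop:apriori}, $d_j\geq cb_j$ and $\int\eta_j'^2\le C$. Translate so that $|\eta_j(0)|\geq\delta_0$, and let $(\eta,\psi)$ be the limit given by Proposition~\ref{prop:limit}. It solves \eqref{eq:euler} and \eqref{eq:bern}, and it inherits \eqref{eq:force}. By \eqref{eq:excess}, \eqref{eq:V}, \eqref{eq:k}, Lemma~\ref{lemm:small}(a) and Fatou's lemma,
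\begin{equation}\label{eq:finite}
\int_\RR(\eta'^2+e_1)+\int_{\{\eta>-\delta\}}(\eta^2+e_0)<\infty .
\end{equation}

Suppose that $\eta(x_n)\le-\delta$ with $|x_n|\to\infty$. By \eqref{eq:finite}, a subsequence of the translates by $x_n$ converges in $C^1_\loc$ to a solution with a constant surface $\eta_\infty\le-\delta$ and with $\psi_x=0$. By \eqref{eq:euler} it is a flow as in Lemma~\ref{lemm:laminar}. Equation \eqref{eq:bern} gives $\eta_\infty=b\lambda$, and \eqref{eq:force} gives $\eta_\infty^2=2b\,\cS$. Hence $\lambda<0$ and $\eta_\infty\lambda=2\cS$, which contradicts that lemma.

So $\eta>-\delta$ outside a compact set. Now \eqref{eq:finite} and uniform continuity show that $(\eta,\psi)$ is a solitary wave.

\smallskip
\noindent\textbf{Step 2: The trough approaches the bed.}
The constant $\delta_0$ is the same for all small $b$. Since $\eta\le bU(1)^2$ and $\|\eta\|_\infty\geq\delta_0$, we have $\min\eta\le-\delta_0$ for small $b$. At the minimum, \eqref{eq:bern} gives $bq^2\geq\delta_0$. If $d\geq d_0$, then Lemma~\ref{lemm:rellich} and \eqref{eq:bern} bound $\eta$ in $C^{1,\alpha}$, so $q\le C(d_0)$. Hence $\min d<d_0$ as soon as $b<\delta_0/C(d_0)^2$.

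\smallskip
\noindent\textbf{Step 3: Absence of stagnation.}
We claim that $\psi_y\geq\cU(\psi)/2$ for the waves in (a), once $\beta$ is large. Consider any sequence of such waves with $\beta_n\to\infty$ and $0<b_n<F_c^2/2$. They inherit \eqref{eq:force}, \eqref{eq:depth} and the first two bounds in \eqref{eq:slope} from their approximations. By \eqref{eq:slope} and Lemma~\ref{lemm:flow} they also satisfy
\[
|\eta_n'|\le\tau_n,\qquad|\partial_x\psi_n|\le\tau_n\partial_y\psi_n,\qquad\text{where }\tau_n\to0 .
\]
Given points $x_n$, put $\rho_n=d_n(x_n)$ and $\hat\psi_n(X,Y)=\psi_n(x_n+\rho_nX,\rho_nY)$. Then $|\Delta\hat\psi_n|\le\Lambda\rho_n^2\le C$, and \eqref{eq:bern} becomes
\[
\beta_n\partial_X\sin\theta_n=\rho_n\big(\eta_n-b_nU(1)^2\big)+\frac{b_n}{\rho_n}|\nabla\hat\psi_n|^2 .
\]
The ratio $b_n/\rho_n$ is bounded by \eqref{eq:depth}. So Lemma~\ref{lemm:rellich} bounds the rescaled surfaces locally in a H\"older space $C^{1,\alpha'}$. Along a subsequence $\rho_n\to\rho$, and $\hat\psi_n$ converges in $C^1_\loc$, up to the boundary, to a function $\hat\psi(Y)$ on the unit strip. By \eqref{eq:euler}, $\hat\psi_Y^2-\rho^2\cU(\hat\psi)^2$ is constant. If $\rho=0$ then $\hat\psi=Y$. If $\rho>0$, the limit is a flow of depth $\rho$ as in Lemma~\ref{lemm:laminar}.

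Suppose first that $\max\eta_n$ stays above a positive constant along a subsequence, and let $x_n$ be a maximum point. Then $\rho>1$. Since $\theta_n(x_n)=0$, \eqref{eq:force} gives $(\rho-1)^2\le F_c^2\cS$ in the limit. This contradicts Lemma~\ref{lemm:laminar}. Hence $\limsup_n\sup\eta_n\le0$.

Now suppose that $\partial_y\psi_n<\cU(\psi_n)/2$ at some point above $x_n$, for every $n$. If $\rho=0$, then $\partial_y\psi_n\to\infty$ uniformly above $x_n$, which is impossible. If $\rho>0$, the limiting flow has $\lambda>0$, so $\rho>1$. This contradicts the previous paragraph, and the claim follows.

Finally, if $U$ is smooth and $\psi_y>0$, then $\Delta\psi=(\cU\cU')(\psi)$ with a smooth right side. If $\eta\in C^{l,\alpha}$ then $q^2\in C^{l-1,\alpha}$, and \eqref{eq:bern} gives $\eta\in C^{l+1,\alpha}$. So the wave is smooth.\qed

\appendix

\section{Proof of a standard estimate}

\begin{proof}[Proof of Lemma~\ref{lemm:rellich}]
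Let $\theta_0=\arctan L_0$, and fix $\nu$ with $1/2<\nu<\min\{3/4,\ \pi/(\pi+2\theta_0)\}$. Use polar coordinates $(r,\varphi)$ centered at $(x_0,d(x_0))$, with $\varphi$ measured from the downward vertical. Write $B_r$ for the discs about this point, and let $r_1=\min\{1,d_0/2\}$.

The set $\Omega\cap B_{r_1}$ lies in the sector $|\varphi|\le\pi/2+\theta_0$, on which $\cos\nu\varphi\geq c>0$. Comparing $1-\psi$ with $Cr^\nu\cos\nu\varphi-\Lambda_0r^2/4$ gives $0\le1-\psi\le Cr^\nu$ in $\Omega\cap B_{r_1}$. Since $1-\psi$ vanishes on the surface, the Caccioppoli inequality gives
\[
\iint_{\Omega\cap B_{2r}}|\nabla\psi|^2\le Cr^{2\nu}\qquad\text{for }r\le r_1/4 .
\]
Let $\zeta$ be a cut-off function for $B_r$ in $B_{2r}$. The field $Z=(2\psi_x\psi_y,\psi_y^2-\psi_x^2)$ is continuous on $\overline\Omega$ and has divergence $2\psi_y\Delta\psi$. Its flux through the surface is $q^2dx$, because $\psi_x=-\eta'\psi_y$ there. Hence
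\[
\int\zeta q^2\,dx=\iint_\Omega Z\cdot\nabla\zeta+2\zeta\psi_y\Delta\psi\le Cr^{2\nu-1}.
\]
The part of the surface above $|x-x_0|\le r/(1+L_0)$ lies in $B_r$. So the lemma holds with $\alpha=2\nu-1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} C. J. Amick and K. Kirchg\"assner, \emph{A theory of solitary water-waves in the presence of surface tension}, Arch. Rational Mech. Anal. 105 (1989), 1--49.

\bibitem{AT} C. J. Amick and J. F. Toland, \emph{On solitary water-waves of finite amplitude}, Arch. Rational Mech. Anal. 76 (1981), 9--95.

\bibitem{BR} J. Bellazzini and D. Ruiz, \emph{Finite energy traveling waves for the Gross--Pitaevskii equation in the subsonic regime}, Amer. J. Math. 145 (2023), 109--149.

\bibitem{BL} T. B. Benjamin and M. J. Lighthill, \emph{On cnoidal waves and bores}, Proc. Roy. Soc. London Ser. A 224 (1954), 448--460.

\bibitem{BBT} J. L. Bona, D. K. Bose and R. E. L. Turner, \emph{Finite-amplitude steady waves in stratified fluids}, J. Math. Pures Appl. 62 (1983), 389--439.

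\bibitem{Bu} B. Buffoni, \emph{Existence and conditional energetic stability of capillary-gravity solitary water waves by minimisation}, Arch. Ration. Mech. Anal. 173 (2004), 25--68.

\bibitem{Burns} J. C. Burns, \emph{Long waves in running water}, Proc. Cambridge Philos. Soc. 49 (1953), 695--706.

\bibitem{CZ} D. R. Cheng and X. Zhou, \emph{Existence of constant mean curvature 2-spheres in Riemannian 3-spheres}, Comm. Pure Appl. Math. 76 (2023), 3374--3436.

\bibitem{CWZ} J. Chu, Z. Wang and Y. Zhang, \emph{Large-amplitude steady solitary water waves with general vorticity}, arXiv:2603.19699.

\bibitem{CSS} A. Constantin, D. Sattinger and W. Strauss, \emph{Variational formulations for steady water waves with vorticity}, J. Fluid Mech. 548 (2006), 151--163.

\bibitem{DZ} L. Du and C. Zou, \emph{Capillary-gravity water waves with compactly supported vorticity II. Continuation and folds of the solution curve}, arXiv:2610.39163.

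\bibitem{GMW} T. Gao, P. A. Milewski and Z. Wang, \emph{Capillary-gravity solitary waves on water of finite depth interacting with a linear shear current}, Stud. Appl. Math. 147 (2021).

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{GW07} M. D. Groves and E. Wahl\'en, \emph{Spatial dynamics methods for solitary gravity-capillary water waves with an arbitrary distribution of vorticity}, SIAM J. Math. Anal. 39 (2007), 932--964.

\bibitem{GW15} M. D. Groves and E. Wahl\'en, \emph{Existence and conditional energetic stability of solitary gravity-capillary water waves with constant vorticity}, Proc. Roy. Soc. Edinburgh Sect. A 145 (2015), 791--883.

\bibitem{GLQW} C. Gui, S. Lai, G. Qin and J. Wei, \emph{Planar Gross--Pitaevskii traveling waves at every subsonic speed}, arXiv:2609.08906.

\bibitem{survey} S. V. Haziot, V. M. Hur, W. Strauss, J. F. Toland, E. Wahl\'en, S. Walsh and M. H. Wheeler, \emph{Traveling water waves --- the ebb and flow of two centuries}, Quart. Appl. Math. 80 (2022), 317--401.

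\bibitem{HW} S. V. Haziot and M. H. Wheeler, \emph{Large-amplitude steady solitary water waves with constant vorticity}, Arch. Ration. Mech. Anal. 247 (2023).

\bibitem{HLTZ} T.-Y. Hsiao, Z. Liang, G. To and Y. Zhang, \emph{Existence of pure capillary solitary waves in constant vorticity flows}, arXiv:2602.01431.

\bibitem{HV} J. K. Hunter and J.-M. Vanden-Broeck, \emph{Solitary and periodic gravity-capillary waves of finite amplitude}, J. Fluid Mech. 134 (1983), 205--219.

\bibitem{Je} L. Jeanjean, \emph{On the existence of bounded Palais--Smale sequences and application to a Landesman--Lazer-type problem set on $\RR^N$}, Proc. Roy. Soc. Edinburgh Sect. A 129 (1999), 787--809.

\bibitem{Li} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case, part 1}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984), 109--145.

\bibitem{Si} D. Sinambela, \emph{Small-amplitude solitary waves for $f$-plane capillary-gravity flows with arbitrary vorticity}, arXiv:2606.27713.

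\bibitem{SWZ} G. Slease, S. Walsh and R. Zhong, \emph{Existence and stability of capillary-gravity wave-borne vortices}, arXiv:2609.29791.

\bibitem{St} M. Struwe, \emph{The existence of surfaces of constant mean curvature with free boundaries}, Acta Math. 160 (1988), 19--64.

\bibitem{WW} E. Wahl\'en and J. Weber, \emph{Global bifurcation of capillary-gravity water waves with overhanging profiles and arbitrary vorticity}, arXiv:2109.06070.

\bibitem{Wh} M. H. Wheeler, \emph{Large-amplitude solitary water waves with vorticity}, SIAM J. Math. Anal. 45 (2013), 2937--2994.

\end{thebibliography}

\end{document}
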